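\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\PSH}{\operatorname{PSH}}
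\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\ddb}{i\partial\bar\partial}

\title[Total Scalar Curvature of K\"ahler Manifolds]
{An Integral Scalar Curvature Estimate for Closed K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed K\"ahler manifold of complex dimension $n$ with
$\Ric\geq-\kappa$ and diameter at most $D$. We prove that its total scalar
curvature is at most $C(n,\kappa D^2)D^{2n-2}$. No lower volume bound or
polarization is assumed, and the power of $D$ is sharp. This answers the
bounded-diameter form of Yau's question on integrals of scalar curvature for
K\"ahler manifolds. The main step is a Skoda inequality whose constants depend
only on the dimension, the Ricci lower bound and the diameter.
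\end{abstract}

\maketitle

\section{Introduction}

Let $(M^m,g)$ be a complete Riemannian manifold with $\Ric_g\geq0$. Yau
\cite[Problem~9]{Yau92} asked whether
\begin{equation}\label{eq:yau}
 r^{2-m}\int_{B(p,r)}\Scal_g\,dV_g
\end{equation}
stays bounded as $r\to\infty$. The uniform version of the question asks for a
bound on \eqref{eq:yau} in terms of $m$ and a lower bound for $r^2\Ric_g$; see
\cite{Naber20}. When the ball is a whole closed manifold, it asks whether a
Ricci lower bound and a diameter bound control the total scalar curvature.
Petrunin \cite{Petrunin09} proved the uniform estimate under a lower bound for
the sectional curvature. Under a two-sided Ricci bound and a lower volume bound,
it follows from the $L^2$ curvature estimate of Jiang--Naber \cite{JN21}.

For K\"ahler manifolds, Liu--Sz\'ekelyhidi \cite{LS22} obtained the estimate from
a Ricci lower bound when the metric is polarized and noncollapsed. Their proof
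rests on the structure of noncollapsed limit spaces. Higher powers of the Ricci
form behave differently: on noncompact manifolds, the top power is integrable
under positive sectional curvature \cite{DPSe26}, but need not be under positive
Ricci curvature \cite{LZ26}.

We answer the question for closed K\"ahler manifolds, allowing arbitrary
collapse.

\begin{theorem}\label{thm:main}
Let $(X,g,\omega)$ be a closed connected K\"ahler manifold of complex dimension
$n$. Suppose that $\Ric_g\geq-\kappa g$ with $\kappa\geq0$, and that
$\diam(X,g)\leq D$. Then
\begin{equation}\label{eq:main}
 \int_X\Scal_g\,dV_g\leq C(n,\kappa D^2)\,D^{2n-2}.
\end{equation}
The same bound holds for $\int_X|\Ric_g|\,dV_g$. In particular, if
$\Ric_g\geq0$, then the total scalar curvature is at most
$C(n)\diam(X,g)^{2n-2}$.
\end{theorem}

The product of a small round sphere and a flat torus shows that the power in
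\eqref{eq:main} is sharp. It also shows that the \emph{average} of the scalar
curvature is not bounded under these assumptions; see
Example~\ref{ex:product}.

The geometric hypotheses enter only through the next theorem. Write
$\PSH(X,\omega)$ for the set of quasi-plurisubharmonic functions
$u\not\equiv-\infty$ with $\omega+\ddb u\geq0$, and $\mu$ for the volume measure
of $g$ normalized to have mass one.

\begin{theorem}\label{thm:skoda}
Under the assumptions of Theorem~\ref{thm:main}, there is
$\alpha=\alpha(n,\kappa D^2)>0$ such that
\begin{equation}\label{eq:skoda}
 \int_X\exp\Bigl(-\frac{\alpha}{D^2}\bigl(u-\sup_Xu\bigr)\Bigr)\,d\mu\leq e
 \qquad\text{for every }u\in\PSH(X,\omega).
\end{equation}
\end{theorem}

For a fixed metric, an inequality of this kind goes back to Skoda
\cite{Skoda72} and Tian \cite{Tian87}. Uniform versions are known along
degenerating families \cite{DGG23,Li24}, where the constants come from
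holomorphic charts on a total space. Guo--Phong--Song--Sturm \cite{GPSS24} work
in the opposite direction and deduce diameter bounds from such integrability.
We are not aware of an earlier estimate with constants as in \eqref{eq:skoda}.

The method has a parallel in Wang's dimension estimate for holomorphic functions
of polynomial growth \cite{Wang26}. Given a vector $F$ of holomorphic functions
and a measure $\nu$, Wang minimizes $\int\log(F^*AF)\,d\nu$ over positive
Hermitian matrices with $\det A=1$. The minimizer is balanced in the sense of
\cite{BLY94,Donaldson09}: it defines a metric for which the density of the given
functions is $\nu$. The problem then reduces to heat-kernel bounds, which need
only Ricci curvature and in which the volume cancels.

Our construction resembles this balancing in its classical limit, where $\log\det A$ becomes the
Monge--Amp\`ere energy $E$ and the density becomes a volume form; see
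\cite{BBGZ13} for this correspondence. The finite-dimensional count of
\cite{Wang26} is not itself invoked. Given $u\in\PSH(X,\omega)$, we minimize
\begin{equation}\label{eq:functional}
 \varphi\longmapsto\log\int_Xe^{\varphi-tu}\,d\mu-E(\varphi).
\end{equation}
A minimizer $\varphi_t$ defines a K\"ahler metric $\omega_t$ with normalized
volume form $e^{\varphi_t-tu}\mu$. After a rescaling, $\omega_t$ has a Ricci
lower bound however singular $u$ may be, and its diameter is bounded for small
$t$. The heat kernel of $\omega_t$ then prevents $\varphi_t$ from reaching $-1$.
This proves \eqref{eq:skoda}.

Theorem~\ref{thm:main} follows by comparing two estimates for the area $A$ of a
free rational curve. Theorem~\ref{thm:skoda} gives the first one, and
bend-and-break produces a curve satisfying the second:
\begin{equation}\label{eq:two}
 \Vol(X)\leq C\,A\,D^{2n-2},\qquad
 A\int_X\Scal_g\,dV_g\leq C\Vol(X).
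\end{equation}
The volume and the area both cancel.

Several ingredients have earlier sources. Demailly--Peternell--Schneider
\cite{DPS93} used an Aubin--Yau equation to produce a Ricci lower bound and then
compared volumes; related diameter estimates appear in \cite{FGS20}. The first
inequality in \eqref{eq:two} uses Demailly's mass concentration
\cite{Demailly93}, and is close in spirit to the volume estimates of Ambro--Ito
\cite{AI20}. The second is the theorem of Miyaoka--Mori \cite{MM86} when
$[\omega]$ is rational. We extend it to K\"ahler classes by a variant of
arguments in \cite{CH20,HP24}, using Ou's characterization of uniruled K\"ahler
manifolds \cite{Ou25}.

Section~2 fixes conventions and recalls comparison estimates. Section~3 studies
the metrics $\omega_t$ and proves Theorem~\ref{thm:skoda}. Sections~4 and~5
establish the two inequalities in \eqref{eq:two}, and Section~5 ends with the
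proof of Theorem~\ref{thm:main}. Section~6 contains further consequences,
examples, and the limits of the result.

\section{Preliminaries}

On a K\"ahler manifold $(X^n,g,\omega)$ we write
$\Ric(\omega)=-\ddb\log\omega^n$ and $\Delta_\omega=\tr_\omega\ddb$. Thus
$\Delta_\omega$ is half the Laplace--Beltrami operator, and
$\Ric(\omega)\geq-\kappa\omega$ means $\Ric_g\geq-\kappa g$. For closed $X$, put
\[
 V=\int_X\omega^n,\qquad \mu=\frac{\omega^n}{V},\qquad
 I=\int_X\Ric(\omega)\wedge\omega^{n-1}=2\pi\,c_1(X)\cdot[\omega]^{n-1}.
\]
Since $\Scal_g=2\tr_\omega\Ric(\omega)$ and $dV_g=\omega^n/n!$, we have
\begin{equation}\label{eq:total}
 \int_X\Scal_g\,dV_g=\frac{2I}{(n-1)!}.
\end{equation}

All Riemannian estimates below are stated for normalized measures. None of them
involves a lower bound for the volume.

\begin{proposition}\label{prop:comparison}
Let $(N^m,h)$ be closed and connected with $\Ric_h\geq-h$, and let $\nu$ be its
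normalized volume measure.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $R\geq1$ and $x\in N$, we have
$\nu(B(x,R))\leq b(m,R)\,\nu(B(x,1))$.
\item Let $k_s(x,y)$ be the heat kernel, with respect to $\nu$, of half the
Laplace--Beltrami operator. If $\diam N\leq L$, then
\[
 C^{-1}\leq k_s(x,y)\leq C,\qquad C=C(m,L,s).
\]
\item If $\diam N\leq L$ and $f\geq0$ is continuous, then
\[
 \int_N\int_N\Bigl(\int_{\gamma_{yz}}f\Bigr)\,d\nu(y)\,d\nu(z)
 \leq C(m,L)\int_Nf\,d\nu.
\]
Here $\gamma_{yz}$ is the minimal geodesic from $y$ to $z$, which is unique for
almost every pair.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is Bishop--Gromov comparison, and (c) is the segment inequality
\cite[Theorem~2.11]{CC96}. The Li--Yau Harnack inequality \cite{LY86} gives
$k_s(x,y)\leq Ck_{2s}(x,z)$ and $k_{s/2}(x,z)\leq Ck_s(x,y)$ for all $y,z$.
Integration in $z$ proves (b).
\end{proof}

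Scaling allows us to work under the normalization
\begin{equation}\label{eq:normalization}
 \Ric(\omega)\geq-\tfrac12\omega,\qquad \diam(X,\omega)\leq L.
\end{equation}

\begin{lemma}\label{lem:L1}
Assume \eqref{eq:normalization}. If $u\in\PSH(X,\omega)$ is smooth and
$\sup_Xu=0$, then
\begin{equation}\label{eq:L1}
 \int_X(-u)\,d\mu\leq C_1=C_1(n,L).
\end{equation}
\end{lemma}

\begin{proof}
Choose $x$ with $u(x)=0$. Since $\Delta_\omega u\geq-n$, we have
$(e^{\Delta_\omega}u)(x)\geq-n$. In other words,
$\int k_1(x,y)(-u(y))\,d\mu(y)\leq n$. Now use $u\leq0$ and the lower bound in
Proposition~\ref{prop:comparison}(b).
\end{proof}

\section{A Balanced Family of K\"ahler Metrics}

In this section we assume \eqref{eq:normalization} and fix a smooth
$u\in\PSH(X,\omega)$ with $\sup_Xu=0$. The constants $C_j$, $t_1$ and $a$ depend
only on $n$ and $L$.

\subsection{Construction of the metrics}

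Let $0\leq t\leq\frac12$. By the theorem of Aubin and Yau \cite{Aubin78,Yau78},
there is a unique smooth function $\varphi_t$ such that
\begin{equation}\label{eq:MA}
 \omega_t=\omega+\ddb\varphi_t>0,\qquad
 \omega_t^n=e^{\varphi_t-tu}\,\omega^n.
\end{equation}
We have $\varphi_0=0$. The normalized volume measure of $\omega_t$ is
$\mu_t=e^{\varphi_t-tu}\mu$.

\begin{remark}
The function $\varphi_t$ minimizes \eqref{eq:functional}. Indeed, for any
K\"ahler potential $\psi$, Jensen's inequality and the concavity of $E$ give
\[
 \log\int_Xe^{\psi-tu}\,d\mu=\log\int_Xe^{\psi-\varphi_t}\,d\mu_t
 \geq\int_X(\psi-\varphi_t)\,d\mu_t\geq E(\psi)-E(\varphi_t).
\]
Only the Euler--Lagrange equation \eqref{eq:MA} is needed below.
\end{remark}

\begin{lemma}\label{lem:basic}
The map $t\mapsto\varphi_t$ is continuous into $C^0(X)$. For
$0\leq t\leq\frac12$ and every Borel set $S\subset X$,
\begin{align}
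 \Ric(\omega_t)&\geq-\omega_t,\label{eq:ricci-t}\\
 \varphi_t-tu&\geq n\log(1-t)\geq-2nt,\label{eq:barrier}\\
 \mu_t(S)&\leq\mu(S)+nt.\label{eq:measure}
\end{align}
\end{lemma}

\begin{proof}
At a maximum of $\varphi_t-\varphi_{t'}$ we have $\omega_t\leq\omega_{t'}$, and
hence $\varphi_t-\varphi_{t'}\leq(t-t')u$. By symmetry,
$\|\varphi_t-\varphi_{t'}\|_\infty\leq|t-t'|\,\|u\|_\infty$.

Applying $-\ddb\log$ to \eqref{eq:MA}, we find
\[
 \Ric(\omega_t)=\Ric(\omega)+\omega-\omega_t+t\,\ddb u
 \geq\bigl(\tfrac12-t\bigr)\omega-\omega_t.
\]
This proves \eqref{eq:ricci-t}.

At a minimum of $\varphi_t-tu$ we have
$\omega_t\geq\omega+t\,\ddb u\geq(1-t)\omega$. Equation \eqref{eq:MA} gives
\eqref{eq:barrier} at that point, and therefore everywhere. Consequently
$\mu_t\geq(1-t)^n\mu\geq(1-nt)\mu$. Applying this to $X\setminus S$ proves
\eqref{eq:measure}, because both measures have mass one.
\end{proof}

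\subsection{The diameter of the new metrics}

\begin{proposition}\label{prop:diameter}
There is $t_1\in(0,\frac12]$ such that $\diam(X,\omega_t)\leq4L+4$ for
$0\leq t\leq t_1$.
\end{proposition}

\begin{proof}
Let $\lambda_1\geq\dots\geq\lambda_n>0$ be the eigenvalues of $\omega_t$ with
respect to $\omega$. Their sum is $n+\Delta_\omega\varphi_t$, which has
$\mu$-average $n$. By \eqref{eq:MA} and \eqref{eq:barrier},
$\sum_j\log\lambda_j\geq-2nt$. Thus
\[
 \int_X\sum_{j=1}^n(\lambda_j-1-\log\lambda_j)\,d\mu\leq2nt.
\]
For every $\lambda>0$,
\[
 \lambda-1-\log\lambda\geq(\sqrt\lambda-1)^2\geq\max(\sqrt\lambda-2,0).
\]
Hence the continuous function $f=\max(\sqrt{\lambda_1}-2,0)$ satisfies
$\int f\,d\mu\leq2nt$.

Write $d_t$ and $B_t$ for the distance and the open balls of $\omega_t$. If
$\gamma_{yz}$ is a minimal geodesic of $\omega$, then
\[
 d_t(y,z)\leq\int_{\gamma_{yz}}\sqrt{\lambda_1}\leq2L+\int_{\gamma_{yz}}f.
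\]
Proposition~\ref{prop:comparison}(c), applied to $\omega$, gives a point $y$ with
\[
 \int_X\max\bigl(d_t(y,z)-2L,0\bigr)\,d\mu(z)\leq C_2t.
\]
Put $R=2L+1$. Markov's inequality and \eqref{eq:measure} yield
\begin{equation}\label{eq:outside}
 \mu_t\bigl(X\setminus B_t(y,R)\bigr)\leq(C_2+n)t.
\end{equation}

Suppose that some point $z$ satisfies $d_t(y,z)=R+1$. Then $B_t(z,1)$ is disjoint
from $B_t(y,R)$, while $B_t(z,2R+1)$ contains $B_t(y,R)$. By \eqref{eq:ricci-t},
Proposition~\ref{prop:comparison}(a) applies to $\omega_t$. With $b=b(2n,2R+1)$,
it gives
\[
 1-(C_2+n)t\leq\mu_t\bigl(B_t(z,2R+1)\bigr)
 \leq b\,\mu_t\bigl(B_t(z,1)\bigr)\leq b(C_2+n)t.
\]
This is false for $t\leq t_1:=[2(1+b)(C_2+n)]^{-1}$. For such $t$, connectedness
implies $X=B_t(y,R+1)$, and the diameter is at most $2R+2$.
\end{proof}

\subsection{A lower bound for the potentials}

\begin{proposition}\label{prop:potential}
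There is $a\in(0,t_1]$ such that $\varphi_t>-1$ on $X$ for $0\leq t\leq a$.
\end{proposition}

\begin{proof}
Let $t\leq\min(t_1,1/(8n))$, and suppose that $\min_X\varphi_t=-1$, attained at
$x$. The function $w=\varphi_t+1$ is nonnegative, vanishes at $x$, and satisfies
\[
 \Delta_{\omega_t}w=n-\tr_{\omega_t}\omega\leq n.
\]
Let $k_s$ be the heat kernel of $\Delta_{\omega_t}$ with respect to $\mu_t$, and
take $s=1/(4n)$. Then
\[
 \int_Xk_s(x,y)\,w(y)\,d\mu_t(y)\leq w(x)+ns=\tfrac14.
\]
By Markov's inequality, the set $S=\{w<\frac12\}=\{\varphi_t<-\frac12\}$ has mass
at least $\frac12$ for the probability measure $k_s(x,\cdot)\mu_t$. In view of
\eqref{eq:ricci-t} and Proposition~\ref{prop:diameter},
Proposition~\ref{prop:comparison}(b) gives $k_s\leq C_3$. Therefore
\begin{equation}\label{eq:S-large}
 \mu_t(S)\geq\frac1{2C_3}.
\end{equation}

On the other hand, $2nt\leq\frac14$, so \eqref{eq:barrier} shows that
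$S\subset\{tu<-\frac14\}$. By \eqref{eq:L1} and \eqref{eq:measure},
\begin{equation}\label{eq:S-small}
 \mu_t(S)\leq(4C_1+n)t.
\end{equation}
Set
\[
 a=\min\Bigl(t_1,\ \frac1{8n},\ \frac1{4C_3(4C_1+n)}\Bigr).
\]
For $t\leq a$, the inequalities \eqref{eq:S-large} and \eqref{eq:S-small} are
incompatible. Thus the continuous function $t\mapsto\min_X\varphi_t$ omits the
value $-1$ on $[0,a]$. It vanishes at $t=0$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skoda}]
First assume \eqref{eq:normalization}. For $u$ as above, \eqref{eq:MA} and
Proposition~\ref{prop:potential} give
\begin{equation}\label{eq:skoda-normalized}
 \int_Xe^{-au}\,d\mu=\int_Xe^{-\varphi_a}\,d\mu_a\leq e.
\end{equation}
Every $u\in\PSH(X,\omega)$ is the decreasing limit of smooth
$u_j\in\PSH(X,\omega)$ \cite{BK07}, and $\sup u_j\to\sup u$. Fatou's lemma extends
\eqref{eq:skoda-normalized} to all $u$ with $\sup u=0$.

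In general, put $\lambda=2\kappa+D^{-2}$. The metric $\lambda\omega$ satisfies
\eqref{eq:normalization} with $L=(1+2\kappa D^2)^{1/2}$, and
$\lambda u\in\PSH(X,\lambda\omega)$. Since $\lambda\geq D^{-2}$, we obtain
\eqref{eq:skoda} with $\alpha=a(n,L)$.
\end{proof}

\section{A Volume Bound from a Free Rational Curve}

In this section $(X,\omega)$ is any closed connected K\"ahler manifold of
dimension $n\geq2$. A nonconstant holomorphic map $f:\PP^1\to X$ is called
\emph{free} if $f^*T_X$ is globally generated. Its area is
$\int_{\PP^1}f^*\omega$.

\begin{theorem}\label{thm:volume}
Let $\delta>0$, and suppose that $e^{-\delta v}$ is integrable for every
$v\in\PSH(X,\omega)$. If $X$ carries a free rational curve of area $A$, then
\begin{equation}\label{eq:volume}
 V\leq2A\Bigl(\frac{4\pi(n-1)}{\delta}\Bigr)^{n-1}.
\end{equation}
\end{theorem}

The proof starts from Demailly's mass concentration \cite[Section~6]{Demailly93}.
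We recall the argument, since the class $[\omega]$ need not be rational.

\begin{lemma}\label{lem:concentration}
Let $(\zeta,w)\in\C\times\C^{n-1}$ be holomorphic coordinates centered at a point
of $X$. If $p,q>0$ and $(2\pi)^npq^{n-1}<V$, then there is $v\in\PSH(X,\omega)$
such that, near the origin,
\begin{equation}\label{eq:pole}
 v\leq G+C,\qquad G=\log\bigl(|\zeta|^{2p}+|w|^{2q}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The smooth plurisubharmonic functions
\[
 G_\varepsilon=\log\bigl((|\zeta|^2+\varepsilon)^p+(|w|^2+\varepsilon)^q\bigr)
\]
decrease to $G$, which is locally bounded away from the origin. Hence
$(\ddb G_\varepsilon)^n\to(\ddb G)^n$ weakly, and the limit has mass
$(2\pi)^npq^{n-1}$ at the origin \cite[Chapter~III, Sections~4 and~7]{DemaillyBook}.
Choose a cutoff function $\theta\geq0$, equal to one on a small closed ball
$\overline B$ about the origin, with $\int\theta(\ddb G)^n<V$. For small
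$\varepsilon$, Yau's theorem \cite{Yau78} gives a smooth K\"ahler potential
$v_\varepsilon$ with
\[
 (\omega+\ddb v_\varepsilon)^n=\theta(\ddb G_\varepsilon)^n+c_\varepsilon\omega^n,
 \qquad c_\varepsilon>0,\qquad\sup_Xv_\varepsilon=0.
\]

Write $\omega=\ddb\rho$ near $\overline B$. At an interior maximum of
$v_\varepsilon+\rho-G_\varepsilon$ on $\overline B$ we would have
$0<\omega+\ddb v_\varepsilon\leq\ddb G_\varepsilon$, contrary to
$c_\varepsilon>0$. On $\partial B$ this function is at most $\rho-G$, which is
bounded. Thus $v_\varepsilon\leq G_\varepsilon+C$ on $B$, with $C$ independent of
$\varepsilon$. A subsequence of $v_\varepsilon$ converges in $L^1$ to some
$v\in\PSH(X,\omega)$. It satisfies \eqref{eq:pole} almost everywhere, and hence
everywhere, by the mean value inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $f$ be the free curve. Choose an affine coordinate $\zeta$ on $\PP^1$ with
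$df\neq0$ at $\zeta=0$. Since $f^*T_X$ is globally generated,
$H^1(\PP^1,f^*T_X)=0$ and deformations of $f$ are unobstructed. Choose $n-1$
sections of $f^*T_X$ whose values at $0$ complete $df(\partial_\zeta)$ to a
basis. They are tangent to a holomorphic family
\[
 \Phi:\PP^1\times\{w\in\C^{n-1}:|w|<2\}\longrightarrow X,\qquad\Phi(\cdot,0)=f,
\]
after a rescaling of $w$. The map $\Phi$ is a local biholomorphism at $(0,0)$, so
$(\zeta,w)$ are coordinates on $X$ near $f(0)$.

Every curve $\Phi_w=\Phi(\cdot,w)$ has area $A$. Put $\ell=A/(2\pi)$. Then
\[
 \Phi_w^*\omega=\ell\,\ddb\log(1+|\zeta|^2)+\ddb h_w,
\]
where the functions $h_w$ on $\PP^1$ can be chosen uniformly bounded for
$|w|\leq1$.

Take $p=2\ell$ and any $q>0$ with $(2\pi)^npq^{n-1}<V$. Let $v$ be given by
Lemma~\ref{lem:concentration}. The function
\[
 W_w(\zeta)=v(\Phi(\zeta,w))+h_w(\zeta)+\ell\log(1+|\zeta|^2)
\]
is subharmonic on $\C$ or identically $-\infty$, and it is at most
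$\ell\log|\zeta|^2+O(1)$ at infinity. The maximum principle, inside and outside
the circle of radius $r\leq1$, gives
\begin{equation}\label{eq:growth}
 \sup_{|\zeta|\leq1}W_w\leq\sup_{|\zeta|=r}W_w+\ell\log\frac1{r^2}.
\end{equation}
For small $w\neq0$, choose $r=|w|^{q/p}$. By \eqref{eq:pole}, the first term on
the right is at most $q\log|w|^2+C$. The second term equals
$-\frac q2\log|w|^2$. We conclude that
\[
 v(\zeta,w)\leq\frac q2\log|w|^2+C
\]
near the origin. Since $e^{-\delta v}$ is integrable, $|w|^{-\delta q}$ is locally
integrable on $\C^{n-1}$. Hence $q<2(n-1)/\delta$.

This holds whenever $(2\pi)^npq^{n-1}<V$. Therefore
$V\leq(2\pi)^np\,(2(n-1)/\delta)^{n-1}$, which is \eqref{eq:volume} because
$p=A/\pi$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Rational curves of small area}

We use the following known results. A line bundle and its first Chern class are
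denoted by the same letter.

\begin{enumerate}[label=\textup{(R\arabic*)},leftmargin=*]
\item \emph{The rational quotient} \cite{Campana92,Campana04,GHS03}. A closed
K\"ahler manifold $X$ has a modification $\sigma:X'\to X$ and a holomorphic
surjection $\pi:X'\to Z$ with connected fibers, such that $X'$ and $Z$ are closed
K\"ahler manifolds and $Z$ is not uniruled. A general fiber $F$ is projective and
rationally connected, and $\sigma$ is an isomorphism near $F$. In particular,
$H^0(F,\Omega_F^j)=0$ for $j>0$.

\item \emph{Uniruledness} \cite{Ou25}; see \cite{BDPP13} for the projective case.
The canonical class of a closed K\"ahler manifold that is not uniruled is
pseudoeffective.

\item \emph{Relative Bergman kernels} \cite{BP08}, \cite[Section~4]{PT18}. Let
$\pi:Y\to U$ be a projective surjection of complex manifolds with connected
fibers. Let $N$ be a line bundle on $Y$ with a smooth semipositive metric
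$e^{-\chi}$, and suppose that $\pi_*\OO(mK_{Y/U}+N)\neq0$. On each general fiber
$F$, put
\[
 \psi=\sup\Bigl\{\log|s|^2:\ s\in H^0(F,mK_F+N),\
 \int_F|s|^{2/m}e^{-\chi/m}\leq1\Bigr\}.
\]
Then $\psi$ extends to the weight of a singular metric on $mK_{Y/U}+N$ with
semipositive curvature current.

\item \emph{Bend-and-break.} Let $F$ be a projective manifold of dimension $r$. An
$\R$-divisor that is not pseudoeffective has negative degree on the members of
some covering family of irreducible curves \cite{BDPP13}. If $C$ is an
irreducible curve with $K_F\cdot C<0$ and $H$ is a nef $\R$-divisor, then every
point of $C$ lies on a rational curve $\Gamma$ with
\[
 H\cdot\Gamma\leq2r\,\frac{H\cdot C}{-K_F\cdot C};
\]
see \cite{MM86} and \cite[Theorem~II.5.8]{Kollar96}. Every rational curve through
a very general point of $F$ is free \cite[Theorem~II.3.11]{Kollar96}.
\end{enumerate}

\begin{lemma}\label{lem:dense}
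In the setting of \textup{(R1)}, the classes $L+\pi^*\beta$, where $L$ is a
$\Q$-line bundle on $X'$ and $\beta\in H^{1,1}(Z,\R)$, are dense in
$H^{1,1}(X',\R)$.
\end{lemma}

\begin{proof}
Let $r=\dim F$, and let $\eta$ be a holomorphic $2$-form on $X'$. Since $F$ has no
nonzero holomorphic $1$-forms or $2$-forms, $\eta=\pi^*\eta_0$ over a dense
Zariski open subset of $Z$. If $\omega'$ is a K\"ahler form on $X'$, then $\eta_0$
is a constant multiple of $\pi_*(\eta\wedge\omega'^r)$. This is a
$\bar\partial$-closed $(2,0)$-current on $Z$, and hence a holomorphic form. Thus
$H^{2,0}(X')=\pi^*H^{2,0}(Z)$.

Consider the morphism of rational Hodge structures
\[
 \Pi:H^2(X',\Q)\longrightarrow H^2(Z,\Q),\qquad
 \Pi(\xi)=\pi_*\bigl(\xi\cup\Td_r(X')\bigr).
\]
The normal bundle of $F$ is trivial, so $\int_F\Td_r(X')=\chi(\OO_F)=1$. The
projection formula gives $\Pi\circ\pi^*=\mathrm{id}$. It follows that $\Pi$ is
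injective on $H^{2,0}(X')$, so $\ker\Pi$ has pure type $(1,1)$, and
\[
 H^{1,1}(X',\R)=(\ker\Pi\otimes\R)\oplus\pi^*H^{1,1}(Z,\R).
\]
By the Lefschetz theorem on $(1,1)$-classes, $\ker\Pi$ consists of classes of
$\Q$-line bundles.
\end{proof}

\begin{proposition}\label{prop:curve}
Let $(X,\omega)$ be a closed connected K\"ahler manifold with $I>0$. Then $X$
carries a free rational curve of area
\begin{equation}\label{eq:curve}
 A\leq\frac{8\pi nV}{I}.
\end{equation}
\end{proposition}

\begin{proof}
Put $\tau=I/(4\pi V)$, so that $(K_X+\tau[\omega])\cdot[\omega]^{n-1}<0$. In
particular, $K_X$ is not pseudoeffective. By (R2), $X$ is uniruled, so the general
fiber in (R1) has dimension $r\geq1$.

By Lemma~\ref{lem:dense}, we can choose $\gamma=L+\pi^*\beta$ such that
$\gamma-\tau\sigma^*[\omega]$ is a K\"ahler class, and so small that
\begin{equation}\label{eq:not-psef}
 (K_{X'}+\gamma)\cdot\sigma^*[\omega]^{n-1}<0.
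\end{equation}
Then $\gamma$ is K\"ahler, and $K_{X'}+\gamma$ is not pseudoeffective.

We claim that
\begin{equation}\label{eq:vanishing}
 \pi_*\OO\bigl(m(K_{X'/Z}+L)\bigr)=0
\end{equation}
for every $m\geq1$ such that $mL$ is a line bundle. Suppose not. Choose a K\"ahler
form $\gamma_0\in\gamma$, a smooth form $\beta_0\in\beta$, and a metric
$e^{-\chi}$ on $mL$ with
$\frac1{2\pi}\ddb\chi=m(\gamma_0-\pi^*\beta_0)$. On a coordinate ball
$U\subset Z$, write $\beta_0=\frac1{2\pi}\ddb b_U$. The weight
$\chi_U=\chi+m\,b_U\circ\pi$ has curvature $m\gamma_0>0$. Hence $\pi$ is locally
projective, and (R3) applies to $\chi_U$.

Let $\psi$ and $\psi_U$ be the fiberwise weights defined as in (R3) from $\chi$
and $\chi_U$. Since $b_U\circ\pi$ is constant on each fiber,
$\psi_U=\psi+m\,b_U\circ\pi$. The positive currents $\frac1{2\pi}\ddb\psi_U$
therefore patch to a global current $\frac1{2\pi}\ddb\psi+m\pi^*\beta_0$ in the
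class $m(K_{X'/Z}+\gamma)$. By (R2), $\pi^*K_Z$ is also pseudoeffective. Thus
$K_{X'}+\gamma$ is pseudoeffective, which contradicts \eqref{eq:not-psef}. This
proves \eqref{eq:vanishing}.

Let $F$ be a very general fiber, regarded as a submanifold of $X$. By
\eqref{eq:vanishing}, no positive multiple of $K_F+L|_F$ has a nonzero section, so
this class is not big. Since $H^{2,0}(F)=0$, the K\"ahler classes $H=[\omega]|_F$
and $L|_F-\tau H$ are ample $\R$-divisors. It follows that $K_F+\tau H$ is not
pseudoeffective.

By (R4), a very general point of $F$ lies on an irreducible curve $C$ with
$-K_F\cdot C>\tau H\cdot C$. Hence it lies on a rational curve $\Gamma$ with
\[
 H\cdot\Gamma\leq\frac{2r}{\tau}\leq\frac{8\pi nV}{I},
\]
and the normalization $f:\PP^1\to\Gamma$ is free in $F$. The bundle $f^*T_X$ is an
extension of a trivial bundle by $f^*T_F$, and $H^1(\PP^1,f^*T_F)=0$. Therefore
$f$ is free in $X$.
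\end{proof}

\subsection{Comparison of the two area bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n=1$, the Gauss--Bonnet theorem bounds the total scalar curvature by $8\pi$.
Let $n\geq2$. By \eqref{eq:total}, we may assume that $I>0$.

Theorem~\ref{thm:skoda} shows that the hypothesis of Theorem~\ref{thm:volume}
holds with $\delta=\alpha/D^2$. Apply that theorem to the curve of
Proposition~\ref{prop:curve}. We obtain
\[
 V\leq\frac{16\pi nV}{I}\Bigl(\frac{4\pi(n-1)D^2}{\alpha}\Bigr)^{n-1}.
\]
Dividing by $V$ gives
\begin{equation}\label{eq:final}
 I\leq16\pi n\Bigl(\frac{4\pi(n-1)}{\alpha}\Bigr)^{n-1}D^{2n-2}.
\end{equation}
Together with \eqref{eq:total}, this proves \eqref{eq:main}.

Finally, $\Ric_g+\kappa g\geq0$ implies $|\Ric_g|\leq\Scal_g+4n\kappa$. Bishop's
inequality gives $\kappa\Vol(X)\leq C(n,\kappa D^2)D^{2n-2}$, and the bound for
$\int_X|\Ric_g|\,dV_g$ follows.
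\end{proof}

\begin{remark}
Sections~4 and~5 use no curvature assumption. They show that every closed
K\"ahler manifold satisfies
\[
 c_1(X)\cdot[\omega]^{n-1}\leq C(n)\,\alpha(X,[\omega])^{1-n},
\]
where $\alpha(X,[\omega])$ is Tian's invariant. Theorem~\ref{thm:skoda} bounds this
invariant from below.
\end{remark}

\section{Examples and Scope}

\subsection{Vanishing orders and Monge--Amp\`ere equations}

Theorem~\ref{thm:skoda} controls the vanishing order of a holomorphic section at
every point, although the hypotheses provide no holomorphic charts of definite
size.

\begin{corollary}\label{cor:order}
Under the assumptions of Theorem~\ref{thm:main}, let $L$ be a Hermitian
holomorphic line bundle whose curvature form is at most $\lambda\omega$, where
$\lambda>0$. Every nonzero $s\in H^0(X,L)$ satisfies
\[
 \ord_xs<\frac{n\lambda D^2}{\alpha}\qquad\text{for all }x\in X.
\]
\end{corollary}

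\begin{proof}
The function $\lambda^{-1}\log|s|^2$ belongs to $\PSH(X,\omega)$. By
\eqref{eq:skoda}, $|s|^{-2\alpha/(\lambda D^2)}$ is integrable. If $s$ vanishes to
order $k$ at $x$, then $|s|\leq C|z|^k$ in coordinates centered at $x$. Hence
$k\alpha/(\lambda D^2)<n$.
\end{proof}

Counting jets at one point now gives $\dim H^0(X,L)\leq C(1+\lambda D^2)^n$ with
$C=C(n,\kappa D^2)$. This is the closed counterpart of the estimate in
\cite{Wang26}.

\begin{corollary}\label{cor:MA}
Under the assumptions of Theorem~\ref{thm:main}, let $p>1$, and let $\varphi$ be a
smooth K\"ahler potential with $(\omega+\ddb\varphi)^n=f\omega^n$ and
$\|f\|_{L^p(\mu)}\leq B$. Then
\[
 \sup_X\varphi-\inf_X\varphi\leq C(n,\kappa D^2,p,B)\,D^2.
\]
\end{corollary}

\begin{proof}
Rescale so that $D=1$. The form of Ko\l odziej's estimate in
\cite[Theorem~A]{DGG23} bounds the oscillation of $\varphi$ in terms of $n$, $p$,
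$B$ and the two constants in a Skoda inequality for $\mu$. These are supplied by
\eqref{eq:skoda}.
\end{proof}

\subsection{Two product examples}

\begin{example}[A collapsing sphere]\label{ex:product}
Let $n\geq2$, and let $X=\PP^1\times T$. Give $\PP^1$ the round metric of radius
$\varepsilon\leq R$, and let $T$ be the flat cubical torus of complex dimension
$n-1$ and side $R$. Then $\Ric\geq0$, the diameter is comparable to $R$, and
\[
 \int_X\Scal\,dV=8\pi R^{2n-2},\qquad \Scal=\frac2{\varepsilon^2}.
\]
Thus the power in \eqref{eq:main} is sharp. As $\varepsilon\to0$, the volume tends
to zero and the average scalar curvature tends to infinity. Both inequalities in
\eqref{eq:two} are equalities up to dimensional constants, for the curves
$\PP^1\times\{y\}$.
\end{example}

\begin{example}[No Ricci lower bound]
By attaching many short thin fingers, one obtains metrics on $\PP^1$ with diameter
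at most one and arbitrarily large area $A$. The product with a unit round sphere
is a K\"ahler surface of bounded diameter and total scalar curvature
$8\pi(A+4\pi)$. Hence the Ricci hypothesis cannot be dropped from
Theorem~\ref{thm:main}. By \eqref{eq:final}, it cannot be dropped from
Theorem~\ref{thm:skoda} either.
\end{example}

\subsection{What is not proved}

Theorem~\ref{thm:main} bounds the integral over a closed manifold at the scale of
its diameter. It does not give a bound for \eqref{eq:yau} on balls much smaller
than the diameter, and it does not answer Yau's question on noncompact K\"ahler
manifolds. Compactness is used to solve \eqref{eq:MA}, to compare the total masses
of $\mu$ and $\mu_t$, and to produce rational curves. The proof says nothing about
metrics that are not K\"ahler, and the constants obtained are far from optimal.

\begin{thebibliography}{99}

\bibitem{AI20} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv.
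Math. \textbf{365} (2020), 107045.

\bibitem{Aubin78} T.~Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les
vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. \textbf{102} (1978),
63--95.

\bibitem{BBGZ13} R.~Berman, S.~Boucksom, V.~Guedj and A.~Zeriahi, \emph{A
variational approach to complex Monge--Amp\`ere equations}, Publ. Math. Inst.
Hautes \'Etudes Sci. \textbf{117} (2013), 179--245.

\bibitem{BP08} B.~Berndtsson and M.~P\u aun, \emph{Bergman kernels and the
pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145}
(2008), 341--378.

\bibitem{BK07} Z.~B\l ocki and S.~Ko\l odziej, \emph{On regularization of
plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135}
(2007), 2089--2093.

\bibitem{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u aun and T.~Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of
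negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem{BLY94} J.-P.~Bourguignon, P.~Li and S.-T.~Yau, \emph{Upper bound for the
first eigenvalue of algebraic submanifolds}, Comment. Math. Helv. \textbf{69}
(1994), 199--207.

\bibitem{Campana92} F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de
Fano}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 539--545.

\bibitem{Campana04} F.~Campana, \emph{Orbifolds, special varieties and
classification theory}, with an appendix, Ann. Inst. Fourier \textbf{54} (2004),
499--665.

\bibitem{CH20} J.~Cao and A.~H\"oring, \emph{Rational curves on compact K\"ahler
manifolds}, J. Differential Geom. \textbf{114} (2020), 1--39.

\bibitem{CC96} J.~Cheeger and T.~H.~Colding, \emph{Lower bounds on Ricci curvature
and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996),
189--237.

\bibitem{DPSe26} V.~Datar, V.~Pingali and H.~Seshadri, \emph{The top Yau--Yang
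conjecture for K\"ahler manifolds with positive sectional curvature},
arXiv:2606.19806.

\bibitem{Demailly93} J.-P.~Demailly, \emph{A numerical criterion for very ample
line bundles}, J. Differential Geom. \textbf{37} (1993), 323--374.

\bibitem{DemaillyBook} J.-P.~Demailly, \emph{Complex Analytic and Differential
Geometry}, online book, 2012.

\bibitem{DPS93} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{K\"ahler
manifolds with numerically effective Ricci class}, Compositio Math. \textbf{89}
(1993), 217--240.

\bibitem{DGG23} E.~Di~Nezza, V.~Guedj and H.~Guenancia, \emph{Families of singular
K\"ahler--Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023), 2697--2762.

\bibitem{Donaldson09} S.~K.~Donaldson, \emph{Some numerical results in complex
differential geometry}, Pure Appl. Math. Q. \textbf{5} (2009), 571--618.

\bibitem{FGS20} X.~Fu, B.~Guo and J.~Song, \emph{Geometric estimates for complex
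Monge--Amp\`ere equations}, J. Reine Angew. Math. \textbf{765} (2020), 69--99.

\bibitem{GHS03} T.~Graber, J.~Harris and J.~Starr, \emph{Families of rationally
connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{GPSS24} B.~Guo, D.~H.~Phong, J.~Song and J.~Sturm, \emph{Diameter
estimates in K\"ahler geometry}, Comm. Pure Appl. Math. \textbf{77} (2024),
3520--3556.

\bibitem{HP24} C.~Hacon and M.~P\u aun, \emph{On the canonical bundle formula and
adjunction for generalized K\"ahler pairs}, arXiv:2404.12007.

\bibitem{JN21} W.~Jiang and A.~Naber, \emph{$L^2$ curvature bounds on manifolds
with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021), 107--222.

\bibitem{Kollar96} J.~Koll\'ar, \emph{Rational Curves on Algebraic Varieties},
Springer, Berlin, 1996.

\bibitem{LY86} P.~Li and S.-T.~Yau, \emph{On the parabolic kernel of the
Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

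\bibitem{Li24} Y.~Li, \emph{Uniform Skoda integrability and Calabi--Yau
degeneration}, Anal. PDE \textbf{17} (2024), 2247--2256.

\bibitem{LS22} G.~Liu and G.~Sz\'ekelyhidi, \emph{Gromov--Hausdorff limits of
K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal.
\textbf{32} (2022), 236--279.

\bibitem{LZ26} G.~Liu and B.~Zhu, \emph{Noncompactifiable K\"ahler threefolds with
positive Ricci curvature}, arXiv:2611.25716.

\bibitem{MM86} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. \textbf{124} (1986), 65--69.

\bibitem{Naber20} A.~Naber, \emph{Conjectures and open questions on the structure
and regularity of spaces with lower Ricci curvature bounds}, SIGMA \textbf{16}
(2020), 104.

\bibitem{Ou25} W.~Ou, \emph{A characterization of uniruled compact K\"ahler
manifolds}, arXiv:2501.18088.

\bibitem{PT18} M.~P\u aun and S.~Takayama, \emph{Positivity of twisted relative
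pluricanonical bundles and their direct images}, J. Algebraic Geom. \textbf{27}
(2018), 211--272.

\bibitem{Petrunin09} A.~Petrunin, \emph{An upper bound for the curvature integral},
St. Petersburg Math. J. \textbf{20} (2009), 255--265.

\bibitem{Skoda72} H.~Skoda, \emph{Sous-ensembles analytiques d'ordre fini ou infini
dans $\C^n$}, Bull. Soc. Math. France \textbf{100} (1972), 353--408.

\bibitem{Tian87} G.~Tian, \emph{On K\"ahler--Einstein metrics on certain K\"ahler
manifolds with $c_1(M)>0$}, Invent. Math. \textbf{89} (1987), 225--246.

\bibitem{Wang26} H.~Wang, \emph{A dimension estimate for polynomial growth
holomorphic functions}, arXiv preprint, October 2026.

\bibitem{Yau78} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler
manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math.
\textbf{31} (1978), 339--411.

\bibitem{Yau92} S.-T.~Yau, \emph{Open problems in geometry}, in Chern---A Great
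Geometer of the Twentieth Century, International Press, 1992, 275--319.

\end{thebibliography}

\end{document}
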